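\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,esint}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lq}{\mathbb{L}_q}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\D}{\partial}
\DeclareMathOperator{\Div}{div}
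\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Parabolic systems with transport noise]{Supremum estimates and full regularity for quasilinear parabolic systems with transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gradient flows of smooth, uniformly convex functionals of vector-valued maps can have unbounded solutions. We prove that if each component is transported by its own Brownian motion of sufficiently large intensity, then the solution from any $L_2$ initial condition is almost surely smooth in space at all positive times. The intensity does not depend on the initial condition, and the noise dissipates no energy. For regular data, global well-posedness only requires the diagonal of the system to be elliptic. With fractional noise of small Hurst index and any positive intensity, we also obtain global smooth solutions of the Shigesada--Kawasaki--Teramoto system in every dimension.
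\end{abstract}
\maketitle

\section{Introduction}
This article concerns systems of stochastic partial differential equations for $u=(u^1,\dots,u^n)$ on the torus $\bT^d$, either of gradient type\footnote{The index $i$ in the noise is summed from $1$ to $d$. The index $j=1,\dots,n$ is not summed.}
\begin{equation}\label{eq:G}
du^j=\Div\big(A^j(\nabla u)+g^j(x)\big)\,dt+\sigma\,\D_iu^j\circ d\beta^{ji}_t,
\end{equation}
or of porous medium type
\begin{equation}\label{eq:P}
du^j=\Delta\big(A^j(u)+g^j(x)\big)\,dt+\sigma\,\D_iu^j\circ d\beta^{ji}_t,
\end{equation}
where the $\beta^{ji}$ are independent Wiener processes.

For scalar equations, among them the porous medium equation with this noise, Dareiotis and Gess \cite{DG} showed by Moser's iteration that solutions stay bounded, and that they become bounded instantly. For systems there is no such theory even when $\sigma=0$, because the vectorial version of Hilbert's 19th problem has a negative answer \cite{Ne,MS}. \v Sver\'ak and Yan \cite{SY} found a smooth, uniformly convex $F$ with bounded Hessian such that $\int F(\nabla u)\,dx$ has an unbounded minimizer.

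We show that the noise removes these singularities.

\begin{theorem*}[see Theorem \ref{thm:smoothing}]
Let $A$ be Lipschitz continuous and strongly monotone, for instance $A=DF$ with $F$ as above, and let $q\geq1$. There exist $\alpha,\sigma_0>0$, depending only on $d,n,q$ and the ellipticity constants, such that for $\sigma\geq\sigma_0$ the solution of \eqref{eq:G} satisfies
\[
\E\sup_{t\in[\rho,T]}\|u_t\|^q_{C^{1+\alpha}}\leq C\rho^{-q(d+3)/4}\big(\|u_0\|_{L_2}+\|g\|_{W^{1,\infty}}\big)^q
\]
for all $u_0\in L_2$ and $\rho\in(0,T/2]$. If $A$ and $g$ are smooth, then almost surely $u_t\in C^\infty$ for all $t\in(0,T]$.
\end{theorem*}

The same holds for \eqref{eq:P}, with $C^\alpha$ and $H^{-1}$ in place of $C^{1+\alpha}$ and $L_2$. The noise only translates the components, so it preserves all their Sobolev norms, and the energy inequality is the deterministic one. The estimate is false for $\sigma=0$, and also if all components are driven by the same Brownian motion (Remark \ref{rem:SY}).

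For regular data, monotonicity is needed only on the diagonal.

\begin{theorem*}[see Theorem \ref{thm:wp}]
Let $A\in C^2$ be Lipschitz continuous, and let each $A^j$ be strongly monotone in its $j$-th argument. There exists $\sigma_0$, depending only on $d,n$ and these two bounds, such that for $\sigma\geq\sigma_0$, Lipschitz $g$ and smooth $u_0$, the systems \eqref{eq:G} and \eqref{eq:P} have a unique global solution with $\nabla u$, respectively $u$, H\"older continuous. It is smooth in space if $A$ and $g$ are smooth.
\end{theorem*}

This covers uniformly quasiconvex integrands with bounded Hessian, for which the deterministic flow can have nowhere smooth solutions \cite{MRS}. It also covers forward-backward systems, which are ill-posed without noise.

If the $\beta^{ji}$ are fractional Brownian motions with Hurst index $\sH<1/2$, both theorems hold for \emph{every} $\sigma>0$. This allows us to treat the Shigesada--Kawasaki--Teramoto (SKT) system \cite{SKT}
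\begin{equation}\label{eq:SKT}
du^j=\Delta\Big(u^j\Big(\theta_j+\sum_{k=1}^na_{jk}u^k\Big)\Big)\,dt+\sigma\,\D_iu^j\circ d\beta^{ji}_t,
\end{equation}
whose diffusion coefficients are unbounded.

\begin{theorem*}[see Theorem \ref{thm:SKT}]
Let $\theta_j>0$, $a_{jk}\geq0$, $\sigma>0$ and $\sH\leq(2d+6)^{-2}$. For every smooth $u_0\geq0$, the system \eqref{eq:SKT} has a unique global non-negative solution that is smooth in space, and for all $q\geq1$
\[
\E\|u\|^q_{L_\infty([0,T]\times\bT^d)}\leq C\big(1+\|u_0\|_{L_\infty}\big)^{q(d+5)}.
\]
\end{theorem*}

If all $a_{jj}$ are positive, then, as in \cite{DG}, the constant $C$ stays bounded when the ellipticity constants $\theta_j$ tend to zero.

The mechanism behind the first two theorems is as follows. In the frame that moves with $u^j$, the $j$-th equation is a scalar equation whose coefficients involve the other components. During the time $r^2$ which diffusion needs to act at length $r$, these travel a distance of order $\sigma r$. Hence the time averages of the coefficients hardly depend on $x$, and $u^j$ nearly solves a scalar equation to which the De Giorgi--Nash--Moser theorem applies. By Brownian scaling the error is equally small at all scales, so it can be absorbed.

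We now relate these results to earlier work. Boundedness and continuity for scalar stochastic equations are studied in \cite{HWW,DGer,DG,ASV}, where the aim is to retain deterministic estimates in the presence of noise. The closest predecessor for systems is the work of Beck and Flandoli \cite{BF}, who raised the question whether noise can prevent singularities of parabolic systems. They proved H\"older continuity for systems that are close to the heat equation, and observed that Stratonovich transport noise regularizes the expectation of solutions of linear systems.

Regularization by transport noise is well developed for linear equations, see e.g.\ \cite{FGP,DGP}. For nonlinear parabolic equations, the scaling limit method of \cite{FGL,Ag} suppresses blow-up with high probability, by a noise with many spatial modes that is chosen according to the size of the data; see also \cite{Ag2} for the Navier--Stokes equations. Here one finite-dimensional noise works for all data with probability one, and the nonlinearity is of top order. We know of no earlier result of this kind for quasilinear systems.

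For the deterministic SKT system, global weak solutions are known under structural conditions such as detailed balance \cite{CDJ}, and global smooth solutions in triangular cases \cite{HNP}. To our knowledge, global regularity for the full system in $d\geq2$ is open.

Several ideas in the proofs are borrowed. Averaging along irregular paths was developed in \cite{CG} and applied to dispersive equations in \cite{ChG}. Our conditioning argument is the one underlying the stochastic sewing lemma \cite{Le}. That different transport velocities weaken the coupling between components was exploited, for small solutions of semilinear systems, in \cite{dRS}. The compactness and absorption steps follow the pattern of \cite{AL,Si}.

\subsection{Notation}
We fix $T>0$, equip $\bT^d=(\bR/2\pi\bZ)^d$ with the normalized Lebesgue measure, and put $\bT_t=[0,t]\times\bT^d$. Functions on $\bT^d$ are identified with periodic functions, and $\|f\|^2_{H^s}=\sum_{\zeta\in\bZ^d}(1\vee|\zeta|)^{2s}|\hat f(\zeta)|^2$. We write $Q_r(t,x)=(t-r^2,t)\times B_r(x)$ and $Q_r=Q_r(0,0)$. The mean of $y$ over a set $Q$ is $y_Q$, and $\osc(y,Q)=\fint_Q|y-y_Q|$. By $\varrho_\varepsilon$ we denote a standard mollifier supported in $B_\varepsilon$, with the convention $\varrho_0*f=f$. Matrices carry the operator norm.

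Let $(\Omega,\cF,(\cF_t)_{t\in\bR},\bP)$ satisfy the usual conditions and carry a two-sided $\bR^{nd}$-valued $(\cF_t)$-Wiener process $B$. For $\sH\in(0,1/2]$ and $t\geq0$ let
\[
\beta_t=\sqrt{2\sH}\int_{-\infty}^t\big((t-s)^{\sH-1/2}-I_{s<0}|s|^{\sH-1/2}\big)\,dB_s,\qquad w_t=(w^1_t,\dots,w^n_t)=\sigma\beta_t .
\]
Thus $\beta$ is a fractional Brownian motion, and a standard Wiener process if $\sH=1/2$. Apart from the H\"older continuity of its paths, we use only that for $0\leq s<t$
\begin{equation}\label{eq:cond}
\text{given $\cF_s$, the vector $w_t$ is Gaussian with covariance $\sigma^2(t-s)^{2\sH}I$.}
\end{equation}
For $v=(v^1,\dots,v^n)$ we set $(S_tv)^j(x)=v^j(x+w^j_t)$.

Section 2 deals with \eqref{eq:G} and \eqref{eq:P}, and Section 3 with \eqref{eq:SKT}. The appendix contains a paralinearization estimate.

\section{Non-Degenerate Quasilinear Systems}

Both \eqref{eq:G} and \eqref{eq:P} can be written as
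\begin{equation}\label{eq:main}
dp^j=\cD\big(A^j(p)+g^j\big)\,dt+\D_ip^j\circ dw^{ji}_t,\qquad p_0=\xi,
\end{equation}
with $\bR^m$-valued unknowns $p^j$, in one of two cases:
\begin{itemize}
\item[(G)] $m=d$, $\cD=\nabla\Div$, $p^j=\nabla u^j$;
\item[(P)] $m=1$, $\cD=\Delta$, $p^j=u^j$.
\end{itemize}
The initial condition is deterministic. The spatial mean of $u$ is conserved, so $p$ and $u_0$ determine $u$. If $\bar\xi$ is the mean of $\xi$, replacing $A$ by $A(\bar\xi+\cdot)-A(\bar\xi)$ reduces matters to $\bar\xi=0$ and $A(0)=0$, which we assume in this section.

Let $V$ be the space of mean zero functions in $L_2(\bT^d;\bR^m)$, which in case (G) are also required to be curl free. On $V$ we have $\cD=\Delta$. If $U\in L_2((0,T);V^n)$ and $\D_tU=\cD J$ with $J\in L_2(\bT_T)$, then taking Fourier coefficients shows that $U\in C([0,T];H^{-1})$ and
\begin{equation}\label{eq:energy}
\frac{d}{dt}\|U\|^2_{H^{-1}}=-2(J,U)_{L_2}.
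\end{equation}

\begin{assumption}\label{as:A}
There are constants $0<\lambda\leq\Lambda$ such that the following hold.
\begin{enumerate}[(i)]
\item $|A(z)-A(\tilde z)|\leq\Lambda|z-\tilde z|$ for all $z,\tilde z\in(\bR^m)^n$.
\item For each $j$, $(A^j(z)-A^j(\tilde z))\cdot(z^j-\tilde z^j)\geq\lambda|z^j-\tilde z^j|^2$ whenever $z^k=\tilde z^k$ for all $k\neq j$.
\item $G:=\|g\|_{W^{1,\infty}}<\infty$.
\end{enumerate}
\end{assumption}

\begin{assumption}[with parameter $\sigma_0\geq1$]\label{as:noise}
There exists $r_0\in(0,1]$ such that $\sigma\delta^{\sH}\geq\sigma_0\delta^{1/2}$ for all $\delta\in(0,r_0^2]$.
\end{assumption}

\begin{remark}\label{rem:noise}
For $\sH=1/2$, Assumption \ref{as:noise} says that $\sigma\geq\sigma_0$. For $\sH<1/2$ and $\sigma>0$ it holds with every $\sigma_0$.
\end{remark}

\begin{definition}\label{def:sol}
A solution of \eqref{eq:main} is an adapted process $p$ with paths in $C([0,T];H^{-1})\cap L_2((0,T);V^n)$ such that, almost surely, $v_t=S_t^{-1}p_t$ satisfies $v_0=\xi$ and
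\[
\D_tv=\cD S^{-1}\big(A(Sv)+g\big)
\]
in the sense of distributions.
\end{definition}

For $\sH=1/2$, It\^o's formula for $\hat p^j_t(\zeta)=e^{\mathrm i\zeta\cdot w^j_t}\hat v^j_t(\zeta)$ shows that this is equivalent to the usual weak formulation, in which the noise reads $\frac{\sigma^2}2\Delta p^j\,dt+\sigma\D_ip^j\,d\beta^{ji}_t$.

Assumption \ref{as:A} is in force throughout the section. Constants called $N$ depend only on $d,n,\lambda,\Lambda$ and the moment $q$. Constants called $C$ may also depend on $T$, $r_0$ and other parameters that are indicated.

\subsection{A priori estimates}
We use the De Giorgi--Nash--Moser theorem in the following form, see \cite[Chapter III, \S\S7, 8, 10]{LSU}. There is $\gamma_0=\gamma_0(d,\lambda,\Lambda)\in(0,1)$ with the following property. Let $W$ be a scalar function, with $W$ and $\nabla W$ square integrable, that solves
\begin{equation}\label{eq:DGN}
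\D_tW=\Div(a\nabla W+b),\qquad az\cdot z\geq\lambda|z|^2,\quad|a|\leq\Lambda,
\end{equation}
with measurable $a$ and $b$. If the equation holds in $Q_{3/4}$ and $b=0$, then the norm of $W$ in $C^{\gamma_0/2,\gamma_0}(Q_{1/2})$ is at most $N\|W\|_{L_2(Q_{3/4})}$. If it holds in $\bT_T$, then the norm in $C^{\gamma_0/2,\gamma_0}(\bT_T)$ is at most $C(\|W_0\|_{W^{1,\infty}}+\|b\|_{L_\infty})$. We fix
\[
\gamma=\gamma_0/2,\qquad\alpha=\gamma/4,\qquad q\geq8(d+1)/\gamma .
\]
Smaller moments are covered by H\"older's inequality.

Let $\cM$ be the convex set of $\Lambda$-Lipschitz maps $\Psi:\bR^m\to\bR^m$ that satisfy $(\Psi(z)-\Psi(\tilde z))\cdot(z-\tilde z)\geq\lambda|z-\tilde z|^2$. The first two lemmas are deterministic and concern one $\bR^m$-valued function $y$, which in case (G) is assumed to be curl free.

\begin{lemma}\label{lem:scalar}
Let $\Psi_t(x,z)$ be measurable and $K$-Lipschitz in $x$, with $\Psi_t(x,\cdot)\in\cM$ and $\Psi_t(x,0)$ bounded. Let $y$ be a square integrable distributional solution of $\D_ty=\cD[\Psi_t(x,y)]$.
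\begin{enumerate}[(i)]
\item If the equation holds in $Q_1$ and $K=0$, then $\|y\|_{C^{\gamma_0/2,\gamma_0}(Q_{1/2})}\leq N\|y\|_{L_2(Q_1)}$.
\item If it holds in $\bT_T$, then $\|y\|_{C^{\gamma_0/2,\gamma_0}(\bT_T)}\leq C(\|y_0\|_{W^{1,\infty}}+K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $J=\Psi_t(x,y)$, and let $\delta_h$ be the difference quotient with step $h$ in the coordinate direction $e_l$. Then
\begin{equation}\label{eq:dq}
\delta_hJ=a_h\delta_hy+b_h,\qquad|b_h|\leq K,
\end{equation}
where the $m\times m$ matrix $a_h$ obeys the bounds in \eqref{eq:DGN}. Indeed, if $|z|=1$, $\eta\cdot z\geq\lambda$ and $|\eta|\leq\Lambda$, then $(\eta\cdot z)I+\eta\otimes z-z\otimes\eta$ obeys these bounds and maps $z$ to $\eta$.

In case (G), the function $W=\int_0^1y_l(\cdot+she_l)\,ds$ satisfies $\nabla W=\delta_hy$ and $\D_tW=\Div\delta_hJ$. Hence it solves \eqref{eq:DGN}, and both claims follow as $h\to0$.

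In case (P) it suffices to show that $\nabla y$ is square integrable on $Q_{3/4}$, respectively $\bT_T$. For then \eqref{eq:dq} yields $\D_lJ=a_l\D_ly+b_l$ with $\lambda\leq a_l\leq\Lambda$ and $|b_l|\leq K$, so that $y$ itself solves \eqref{eq:DGN}. In (ii), the identity \eqref{eq:energy} for $\delta_hy$, together with \eqref{eq:dq}, bounds $\delta_hy$ in $L_2(\bT_T)$ uniformly in $h$. In (i), take a smooth cut-off $\phi$ that equals one on $Q_{3/4}$ and vanishes near the parabolic boundary of $Q_1$. Then $Z=\phi\delta_hy$ solves
\[
\D_tZ=\Delta(a_hZ)-2\Div(\delta_hJ\,\nabla\phi)+\delta_hJ\,\Delta\phi+\delta_hy\,\D_t\phi .
\]
The last three terms are bounded in $L_2((-1,0);H^{-2}(\bR^d))$ uniformly in $h$. Testing with $(1-\Delta)^{-1}Z$ and using Gronwall's lemma bounds $Z$ in $L_2(Q_1)$ uniformly in $h$.
\end{proof}

The next lemma allows for errors that are small only after integration in time. Let $[y]$ be the seminorm of $H^{\gamma/4}(Q_1)$, that is,
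\[
[y]^2=\int_{Q_1}\int_{Q_1}\frac{|y(X)-y(X')|^2}{|X-X'|^{d+1+\gamma/2}}\,dX\,dX' .
\]

\begin{lemma}\label{lem:compact}
There exists $N_0$, and for each $\theta\in(0,1/2]$ a constant $N_\theta$, with the following property. Let $\Psi_t\in\cM$ be measurable in $t$, with $\Psi_t(0)$ bounded. If $y\in H^{\gamma/4}(Q_1)$ and $F\in L_2(Q_1)$ satisfy $\D_ty=\cD(\Psi_t(y)+\D_tF)$, then
\[
\osc(y,Q_\theta)\leq N_0\theta^{\gamma_0}[y]+N_\theta\|F\|_{L_2(Q_1)} .
\]
\end{lemma}

\begin{proof}
Suppose that for some $\theta$ there are $y^l,\Psi^l,F^l$ that violate the estimate with $N_\theta=l$. Then $[y^l]>0$. For $c\in\bR^m$ and $M>0$, the hypotheses are preserved if $y,\Psi_t,F$ are replaced by $(y-c)/M$, $(\Psi_t(c+M\,\cdot)-\Psi_t(c))/M$, $F/M$. So we may assume that $(y^l)_{Q_1}=0$, $[y^l]=1$ and $\Psi^l_t(0)=0$. Then $\|y^l\|_{L_2(Q_1)}\leq N$, and therefore $F^l\to0$ in $L_2(Q_1)$.

Along a subsequence, $y^l\to y$ in $L_2(Q_1)$, and $\Psi^l_\cdot(z)\to\Psi_\cdot(z)$ weakly-$*$ in $L_\infty(-1,0)$ for all rational $z$. The inequalities defining $\cM$ are convex constraints, so $\Psi_t$ extends to an element of $\cM$ for almost every $t$. Approximating $y$ by simple functions with rational values and using the uniform Lipschitz bound, we see that $\Psi^l_t(y^l)\rightharpoonup\Psi_t(y)$ in $L_2(Q_1)$. Thus $\D_ty=\cD\Psi_t(y)$, and Lemma \ref{lem:scalar} gives
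\[
N_0\theta^{\gamma_0}\leq\osc(y,Q_\theta)\leq N\theta^{\gamma_0}.
\]
Since $N$ is independent of $\theta$, this is a contradiction if $N_0>N$.
\end{proof}

\begin{lemma}\label{lem:mart}
Let $X$ be a progressively measurable process and $0<\delta\leq a\leq b$. Then, with norms taken in $L_q(\Omega)$,
\[
\Big\|\sup_{t\in[a,b]}\Big|\int_a^tX_s\,ds\Big|\Big\|\leq\int_a^b\|\E(X_s|\cF_{s-\delta})\|\,ds+N\Big(\delta\int_a^b\|X_s\|^2\,ds\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $D_s=I_{s\leq b}(X_s-\E(X_s|\cF_{s-\delta}))$. For each $s\in[a,a+\delta)$, the variables $(D_{s+l\delta})_{l\geq0}$ are martingale differences. By the Burkholder--Davis--Gundy and Minkowski inequalities, the maximum of their partial sums has norm at most $N(\sum_l\|D_{s+l\delta}\|^2)^{1/2}$. It remains to integrate over $s$ and to apply the Cauchy--Schwarz inequality.
\end{proof}

We approximate \eqref{eq:main} by mollifying only the off-diagonal dependence. Writing the $j$-th argument of $A^j$ first, we set for $\varepsilon\in[0,1]$
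\[
A^j_\varepsilon[p]=A^j\big(p^j,(\varrho_\varepsilon*p^k)_{k\neq j}\big),
\]
and consider
\begin{equation}\label{eq:approx}
\D_tv=\cD S^{-1}\big(A_\varepsilon[Sv]+g\big),\qquad v_0=\xi .
\end{equation}
We put $v_t=\xi$ for $t<0$. Regularity will be measured in $\Lq:=L_q(\Omega\times\bT^d)$, because this norm is invariant under random translations. Let
\[
[f]_\gamma=\sup_{h\in\bR^d\setminus\{0\}}\frac{\|f(\cdot+h)-f\|_{\Lq}}{|h|^\gamma},\qquad M(t)=\sum_j[v^j_t]_\gamma,\qquad M(s,t)=\sup_{[s,t]}M .
\]
As $v_t$ has mean zero, $\|v_t\|_{\Lq}\leq NM(t)$. In the next three lemmas, $v$ is an adapted $V^n$-valued solution of \eqref{eq:approx} that is continuous on $\bT_T$ and satisfies $M(0,T)<\infty$.

\begin{lemma}\label{lem:time}
For $s<t\leq T$ and $\rho\in[0,T/2]$ we have
\begin{align}
\|v_t-v_s\|_{\Lq}&\leq N(t-s)^{\gamma/2}\big(M(s,t)+G\big),\label{eq:time}\\
\E\|v\|^q_{C^\alpha([\rho,T]\times\bT^d)}&\leq C\big(M(\rho,T)+G\big)^q.\label{eq:embed}
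\end{align}
\end{lemma}

\begin{proof}
We have $\D_tv=\cD J$, where $J=0$ for negative times and $[J_t]_\gamma\leq N(M(t)+G)$. For any $f$ and $\ell>0$,
\[
\|f-\varrho_\ell*f\|_{\Lq}\leq\ell^\gamma[f]_\gamma,\qquad\|\cD\varrho_\ell*f\|_{\Lq}\leq N\ell^{\gamma-2}[f]_\gamma .
\]
Taking $\ell=(t-s)^{1/2}$, and applying the first bound to $v_s,v_t$ and the second to $J$, gives \eqref{eq:time}. By Fubini's theorem, the right-hand side of \eqref{eq:embed} therefore bounds the $q$-th moment of the norm of $v$ in $W^{3\gamma/8,q}((\rho,T)\times\bT^d)$. By the choice of $q$, this space embeds into $C^\alpha$.
\end{proof}

Fix $j$. The component $v^j$ solves $\D_tv^j=\cD[\Psi_t(x,v^j)]$ on $(-\infty,T)\times\bT^d$, where
\[
\Psi_t(x,z)=\begin{cases}A^j\big(z,(\varrho_\varepsilon*v^k_t(x+w^k_t-w^j_t))_{k\neq j}\big)+g^j(x-w^j_t),&t\geq0,\\ \lambda(z-\xi^j(x)),&t<0.\end{cases}
\]
Note that $\Psi_t(x,\cdot)\in\cM$. The explicit dependence of $\Psi$ on $x$ is measured by
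\[
f^h_t(x)=\Psi_t(x,v^j_t(x))-\Psi_t(x+h,v^j_t(x)).
\]
The following lemma is the only place where the noise enters the H\"older estimate. Without the factor $\sigma_0^{-\gamma/2}$ it would be trivial.

\begin{lemma}\label{lem:average}
Let Assumption \ref{as:noise} hold. If $r\leq r_0$, $|h|\leq2r$ and $a\leq b\leq(a+r^2)\wedge T$, then
\[
\Big\|\int_a^bf^h_t\,dt\Big\|_{\Lq}\leq Nr^{2+\gamma}\Big(\sigma_0^{-\gamma/2}M(a-r^2,b)+G+I_{a<0}M(0)\Big).
\]
\end{lemma}

\begin{proof}
The last two terms on the right account for $g$ and for negative times. So we assume $a\geq0$, omit the term with $g$ from $f^h$, and write $\bar M=M(a-r^2,b)$. For $\bw\in(\bR^d)^n$ define
\[
\Theta_s(\bw)(x)=A^j\big(v^j_s(x),(\varrho_\varepsilon*v^k_s(x+\bw^k-\bw^j))_{k\neq j}\big).
\]
Then $f^h_t=\Theta_t(w_t)-\Theta_t(w_t-\bh)$, where $\bh\in(\bR^d)^n$ has $h$ in the $j$-th entry and zeros elsewhere. Let $s,t\in[a-r^2,b]$, let $\bw$ be any random vector, and let $\be$ be deterministic. The Lipschitz continuity of $A$, the translation invariance of the norm and \eqref{eq:time} give
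\begin{align}
\|\Theta_s(\bw+\be)-\Theta_s(\bw)\|_{\Lq}&\leq N|\be|^\gamma\bar M,\label{eq:Th1}\\
\|\Theta_t(\bw)-\Theta_s(\bw)\|_{\Lq}&\leq N|t-s|^{\gamma/2}(\bar M+G).\label{eq:Th2}
\end{align}

Let $\delta=r^2/\sigma_0$. By \eqref{eq:Th1}, the times $t\leq\delta$ contribute at most $N\delta r^\gamma\bar M$ to the integral, so we may assume $a\geq\delta$. We freeze the solution, but not the noise, and set
\[
X_t=\Theta_{t-\delta}(w_t)-\Theta_{t-\delta}(w_t-\bh).
\]
By \eqref{eq:Th1} and \eqref{eq:Th2},
\begin{equation}\label{eq:X}
\|X_t\|_{\Lq}\leq Nr^\gamma\bar M,\qquad\|f^h_t-X_t\|_{\Lq}\leq N\sigma_0^{-\gamma/2}r^\gamma(\bar M+G).
\end{equation}
Let $\bar w=\E(w_t|\cF_{t-\delta})$ and $\varsigma=\sigma\delta^{\sH}$, so that $\varsigma\geq\sigma_0^{1/2}r$. Let $\varphi$ be the standard Gaussian density on $\bR^{nd}$. Since $\Theta_{t-\delta}$ is $\cF_{t-\delta}$-measurable, \eqref{eq:cond} and a change of variables yield
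\[
\E(X_t|\cF_{t-\delta})=\int\big(\Theta_{t-\delta}(\bar w+\varsigma\be)-\Theta_{t-\delta}(\bar w)\big)\big(\varphi(\be)-\varphi(\be+\bh/\varsigma)\big)\,d\be .
\]
Here $\Theta_{t-\delta}(\bar w)$ could be subtracted because the second factor has integral zero. As $|\bh|/\varsigma\leq2$, we have $\int|\be|^\gamma|\varphi(\be)-\varphi(\be+\bh/\varsigma)|\,d\be\leq Nr/\varsigma$. Hence, by \eqref{eq:Th1},
\[
\|\E(X_t|\cF_{t-\delta})\|_{\Lq}\leq Nr\varsigma^{\gamma-1}\bar M\leq N\sigma_0^{-(1-\gamma)/2}r^\gamma\bar M .
\]
Lemma \ref{lem:mart}, applied on the probability space $\Omega\times\bT^d$, now gives
\[
\Big\|\int_a^bX_t\,dt\Big\|_{\Lq}\leq Nr^{2+\gamma}\big(\sigma_0^{-(1-\gamma)/2}+\sigma_0^{-1/2}\big)\bar M .
\]
Since $\gamma<1/2$, this and \eqref{eq:X} prove the claim.
\end{proof}

We come to the main estimate. Let $\cE(t)=(\E\|v_t\|^q_{H^{-1}})^{1/q}$.

\begin{lemma}\label{lem:key}
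There exists $\sigma_0=\sigma_0(d,n,\lambda,\Lambda,q)$ such that under Assumption \ref{as:noise}, for all $t\in[0,T]$ and $R\in(0,r_0]$,
\begin{equation}\label{eq:key}
M(t)\leq2^{-d-2}M(t-2R^2,t)+N\big(R^{-(d+3)/2}\cE(t)+G+I_{t<R^2}M(0)\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\bar M=M(t-2R^2,t)$ and $\bar G=G+I_{t<R^2}M(0)$. Fix $j$ and $r\leq R$. For $x_0\in\bT^d$ and $(s,x)\in Q_1$ put
\begin{gather*}
y(s,x)=v^j_{t+r^2s}(x_0+rx),\qquad\bar\Psi_s(z)=\fint_{B_1}\Psi_{t+r^2s}(x_0+rx',z)\,dx',\\
F(s,x)=r^{-2}\fint_{B_1}\int_{t-r^2}^{t+r^2s}f^{r(x'-x)}_{t'}(x_0+rx)\,dt'\,dx' .
\end{gather*}
Then $\bar\Psi_s\in\cM$ and $\D_sy=\cD(\bar\Psi_s(y)+\D_sF)$. We regard $[y]$ and $\|F\|_{L_2(Q_1)}$ as functions of $(\omega,x_0)$. Minkowski's inequality, \eqref{eq:time} and Lemma \ref{lem:average} give
\[
\big\|[y]\big\|_{\Lq}\leq Nr^\gamma(\bar M+G),\qquad\big\|\|F\|_{L_2(Q_1)}\big\|_{\Lq}\leq Nr^\gamma\big(\sigma_0^{-\gamma/2}\bar M+\bar G\big).
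\]
Applying Lemma \ref{lem:compact} for almost every $(\omega,x_0)$, we obtain
\[
\|\osc(v^j,Q_{\theta r}(t,\cdot))\|_{\Lq}\leq Nr^\gamma\Big(\big(\theta^{\gamma_0}+N_\theta\sigma_0^{-\gamma/2}\big)\bar M+(1+N_\theta)\bar G\Big).
\]
Let $\kappa\in(0,1)$. Since $\gamma<\gamma_0$, we can choose first $\theta$ and then $\sigma_0$, depending on $\kappa$, so that
\begin{equation}\label{eq:camp}
\|\osc(v^j,Q_\ell(t,\cdot))\|_{\Lq}\leq\ell^\gamma(\kappa\bar M+N_\kappa\bar G)\qquad\text{for all }\ell\leq\theta R .
\end{equation}

If $Q_\ell(t,x')\subset Q_{2\ell}(t,x)$, the means of $v^j$ over these two cylinders differ by at most $2^{d+2}\osc(v^j,Q_{2\ell}(t,x))$. By continuity, the means over $Q_\ell(t,x)$ tend to $v^j_t(x)$ as $\ell\to0$. Summing \eqref{eq:camp} over $\ell=2^{1-l}|h|$, $l\geq0$, we therefore get for $|h|\leq\theta R/2$
\[
|h|^{-\gamma}\|v^j_t(\cdot+h)-v^j_t\|_{\Lq}\leq N(\kappa\bar M+N_\kappa\bar G).
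\]
For $|h|>\theta R/2$ we take $\ell=\kappa^{1/\gamma}\theta R/2$ and use $\|\varrho_\ell*v_t\|_{L_\infty}\leq N\ell^{-1-d/2}\|v_t\|_{H^{-1}}$. The same quotient is then at most
\[
2(\theta R/2)^{-\gamma}\big(\ell^\gamma\bar M+N\ell^{-1-d/2}\cE(t)\big)\leq2\kappa\bar M+N_\kappa R^{-(d+3)/2}\cE(t).
\]
It remains to sum over $j$ and to fix $\kappa$ small enough.
\end{proof}

\begin{lemma}\label{lem:uniform}
Let Assumption \ref{as:noise} hold with $\sigma_0$ from Lemma \ref{lem:key}, and let $\xi\in V^n\cap W^{1,\infty}$. For each $\varepsilon\in(0,1]$, equation \eqref{eq:approx} has a unique adapted solution $v^\varepsilon$. With $C$ independent of $\varepsilon$, it satisfies
\begin{equation}\label{eq:uniform}
M(0,T)+\big(\E\|v^\varepsilon\|^q_{C^\alpha(\bT_T)}\big)^{1/q}\leq C\big(\|\xi\|_{W^{1,\infty}}+G\big).
\end{equation}
\end{lemma}

\begin{proof}
Since $\|\varrho_\varepsilon*f\|_{W^{1,\infty}}\leq C_\varepsilon\|f\|_{H^{-1}}$, Assumption \ref{as:A} implies
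\[
(A_\varepsilon[p]-A_\varepsilon[\tilde p],p-\tilde p)_{L_2}\geq\tfrac\lambda2\|p-\tilde p\|^2_{L_2}-C_\varepsilon\|p-\tilde p\|^2_{H^{-1}}.
\]
Take the closure of $V^n$ in $H^{-1}$ as pivot space. The right-hand side of \eqref{eq:approx} is then a predictable, Lipschitz continuous operator from $V^n$ to its dual, which satisfies the monotonicity and coercivity conditions of \cite{KR}. Hence there is a unique adapted solution. By \eqref{eq:energy}, $\sup_t\|v^\varepsilon_t\|_{H^{-1}}$ has a deterministic bound, which depends on $\varepsilon$. The same is then true for the Lipschitz constant of $\Psi$ in $x$. So by Lemma \ref{lem:scalar} (ii), $v^\varepsilon$ is continuous and $M(0,T)<\infty$.

We may thus take the supremum over time in \eqref{eq:key} with $R=r_0$ and absorb the first term. This gives
\[
M(0,t)\leq C\big(\sup_{s\leq t}\cE(s)+G+M(0)\big).
\]
On the other hand, by \eqref{eq:energy} and Minkowski's inequality,
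\[
\cE(t)^2\leq\|\xi\|^2_{H^{-1}}+N\int_0^t\big(M(0,s)^2+G^2\big)\,ds .
\]
Gronwall's lemma and \eqref{eq:embed} yield \eqref{eq:uniform}.
\end{proof}

In particular, $v^\varepsilon$ solves the original equation up to a small error:
\begin{equation}\label{eq:error}
\begin{gathered}
\D_tv^\varepsilon=\cD\big(S^{-1}(A(Sv^\varepsilon)+g)+R^\varepsilon\big),\\
\sup_{t\leq T}\|R^\varepsilon_t\|_{\Lq}\leq C\varepsilon^\gamma\big(\|\xi\|_{W^{1,\infty}}+G\big).
\end{gathered}
\end{equation}

\subsection{Well-posedness}
To let $\varepsilon\to0$ without monotonicity, we need an energy estimate for linear systems in which only the di*(continued)*

%% The sentence above continues:
agonal is elliptic. It is essential that $\sigma_0$ does not depend on the modulus of continuity of the coefficients.

\begin{lemma}\label{lem:linear}
There exists $\sigma_0=\sigma_0(d,n,\lambda,\Lambda)$ such that under Assumption \ref{as:noise} the following holds. Let $\tau\leq T$ be a stopping time, $\mu\in(0,1)$ and $K>0$. Let $a=(a^{jk})$ be an adapted matrix field with $m\times m$ blocks which, on $\{\tau>0\}$, satisfies in $\bT_\tau$
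\[
|a|\leq\Lambda,\qquad a^{jj}z\cdot z\geq\lambda|z|^2,\qquad\|a\|_{C^\mu(\bT_\tau)}\leq K .
\]
Let $U$ be an adapted $V^n$-valued process with $\E\int_0^\tau\|U\|^2_{L_2}dt<\infty$ and
\[
\D_tU=\cD(S^{-1}aSU+R)\quad\text{on }[0,\tau].
\]
Then, with $C$ depending also on $K$ and $\mu$,
\begin{equation}\label{eq:linear}
\E\sup_{t\leq\tau}\|U_t\|^2_{H^{-1}}+\E\int_0^\tau\|U\|^2_{L_2}dt\leq C\,\E\Big(\|U_0\|^2_{H^{-1}}+\int_0^\tau\|R\|^2_{L_2}dt\Big).
\end{equation}
\end{lemma}

\begin{proof}
Extend $U$ and $R$ by zero outside $[0,\tau]$, and let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L_2(\Omega\times\bR\times\bT^d)$. Denote the expectation on the right of \eqref{eq:linear} by $D$. We may assume $D<\infty$, and then $\E\|U_\tau\|^2_{H^{-1}}<\infty$ by \eqref{eq:energy}. Let $b_t$ be the off-diagonal part of $I_{\tau>0}a_{t\wedge\tau}$. By \eqref{eq:energy},
\begin{equation}\label{eq:lin1}
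\E\|U_\tau\|^2_{H^{-1}}+\lambda\|U\|^2\leq ND+2|\langle bSU,SU\rangle| .
\end{equation}

For $l\geq0$ let $P_l$ be the orthogonal projection onto the frequencies $2^l\leq|\zeta|<2^{l+1}$. We delay each block by $\delta_l=4^{-l}/\sigma_0$, setting $U^l_t=P_lU_{t-\delta_l}$ and $\tilde U=\sum_lU^l$. Note that $\|\tilde U\|=\|U\|$. With $J=S^{-1}aSU+R$ we have, for almost every $t$,
\[
P_lU_t-U^l_t=I_{[0,\delta_l]}(t)P_lU_0-I_{[\tau,\tau+\delta_l]}(t)P_lU_\tau+\int_{t-\delta_l}^t\cD P_lJ_s\,ds .
\]
Taking squared norms and summing over $l$ gives
\begin{equation}\label{eq:lin2}
\|U-\tilde U\|^2\leq N\sigma_0^{-1}\big(\|U\|^2+\E\|U_\tau\|^2_{H^{-1}}+D\big).
\end{equation}

Next we estimate $\langle bS\tilde U,S\tilde U\rangle=\sum_{l,l'}\langle bSU^l,SU^{l'}\rangle$. In the pairings of $U^l$ with $\sum_{l'\leq l-2}U^{l'}$, the frequencies $|\zeta|\leq2^{l-1}$ of $b$ do not contribute. As $b$ is within $NK2^{-\mu l}$ of a trigonometric polynomial with these frequencies, such pairings are at most $C2^{-\mu l}\|U^l\|\|U\|$.

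If $|l-l'|\leq1$, let $\delta=\delta_l\wedge\delta_{l'}$. Both $U^l_t$ and $U^{l'}_t$ are $\cF_{t-\delta}$-measurable and vanish for $t<\delta$. Replacing $b_t$ by $b_{t-\delta}$ costs at most $C2^{-\mu l}\|U^l\|\|U^{l'}\|$. We then condition on $\cF_{t-\delta}$. The matrix $b$ only couples different components, and by \eqref{eq:cond} their translations are conditionally independent. Each translation is therefore replaced by $e^{\varsigma^2\Delta/2}$, with $\varsigma=\sigma\delta^{\sH}$, composed with another translation. If $\delta\leq r_0^2$, which holds for all but finitely many $l$, then $\varsigma^24^l\geq\sigma_0/4$, and the result is at most $Ne^{-\sigma_0/8}\|U^l\|\|U^{l'}\|$. Altogether,
\begin{equation}\label{eq:lin3}
|\langle bS\tilde U,S\tilde U\rangle|\leq Ne^{-\sigma_0/8}\|U\|^2+C\|U\|\sum_l2^{-\mu l}\|P_lU\| .
\end{equation}
Splitting the sum at a large index, we bound the last term by $\frac\lambda8\|U\|^2+C\,\E\int_0^\tau\|U\|^2_{H^{-1}}dt$. For large $\sigma_0$, \eqref{eq:lin1}--\eqref{eq:lin3} now give
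\[
\E\|U_\tau\|^2_{H^{-1}}+\|U\|^2\leq CD+C\,\E\int_0^\tau\|U\|^2_{H^{-1}}dt .
\]
We apply this with $\tau\wedge t$ in place of $\tau$ and use Gronwall's lemma. The bound for the supremum then follows from \eqref{eq:energy}.
\end{proof}

From now on $\sigma_0=\sigma_0(d,n,\lambda,\Lambda,q)$ is the larger of the constants in Lemmas \ref{lem:key} and \ref{lem:linear}.

\begin{theorem}\label{thm:wp}
Let Assumptions \ref{as:A}--\ref{as:noise} hold, let $A\in C^2$ and $\xi\in V^n\cap W^{1,\infty}$. Then \eqref{eq:main} has a solution $p$ that is almost surely H\"older continuous on $\bT_T$, and
\[
\E\sup_{t\leq T}\|p_t\|^q_{C^\alpha}\leq C\big(\|\xi\|_{W^{1,\infty}}+G\big)^q .
\]
Every H\"older continuous solution, even one defined only up to a stopping time, coincides with $p$. If $A$ and $g$ are smooth, then almost surely $p\in C((0,T];C^\infty)$. If $\xi$ is smooth as well, then $p\in C([0,T];C^\infty)$.
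\end{theorem}

\begin{proof}
\emph{Step 1: Existence and uniqueness.} Let $p^\varepsilon=Sv^\varepsilon$ and $\mu=\alpha\sH/2$. Since $w$ has paths in $C^{\sH/2}$, \eqref{eq:uniform} shows that $\|p^\varepsilon\|_{C^\mu(\bT_T)}$ is bounded in probability. Given $\varepsilon,\varepsilon'$ and $L$, let
\[
\tau=T\wedge\inf\big\{t:\|p^\varepsilon\|_{C^\mu(\bT_t)}+\|p^{\varepsilon'}\|_{C^\mu(\bT_t)}>L\big\}.
\]
Then $\bP(\tau<T)\to0$ as $L\to\infty$, uniformly in $\varepsilon,\varepsilon'$. Lemma \ref{lem:linear} applies to
\[
U=v^\varepsilon-v^{\varepsilon'},\qquad a=\int_0^1DA\big(sp^\varepsilon+(1-s)p^{\varepsilon'}\big)\,ds,\qquad R=R^\varepsilon-R^{\varepsilon'},
\]
with $K$ depending only on $A$ and $L$. By \eqref{eq:error}, $v^\varepsilon$ is therefore Cauchy in probability in $C([0,T];H^{-1})\cap L_2(\bT_T)$. Its limit $v$ defines a solution $p=Sv$, which inherits \eqref{eq:uniform} by lower semicontinuity and Fatou's lemma. The same argument with $R=0$ and $\mu=1/L$ proves uniqueness.

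\emph{Step 2: Smoothness.} Let $\mu=\alpha\sH/2$ and $\tau=T\wedge\inf\{t:\|p\|_{C^\mu(\bT_t)}>L\}$. Let $\Pi_l$ and $R_l(p)$ be as in Lemma \ref{lem:para}, and let $\psi$ be a smooth function of time. Then $U=\psi\Pi_lv$ satisfies the hypotheses of Lemma \ref{lem:linear} with
\[
a=DA(p),\qquad R=\psi S^{-1}\big(R_l(p)+\Pi_lg\big)+\psi'\Delta^{-1}\Pi_lv .
\]
For $s\geq0$, we multiply \eqref{eq:linear} by $4^{l(s+\mu)}$ and sum over $l$. By Lemma \ref{lem:para},
\begin{multline*}
\E\sup_{t\leq\tau}\|\psi v\|^2_{H^{s+\mu-1}}+\E\int_0^\tau\|\psi v\|^2_{H^{s+\mu}}dt\\
\leq C\Big(1+\|\psi_0\xi\|^2_{H^{s+\mu-1}}+\E\int_0^\tau(\psi^2+|\psi'|^2)\|v\|^2_{H^s}dt\Big),
\end{multline*}
where $C$ depends also on $A,g,L,\mu,s$ and $\psi$. We iterate this for $k=1,2,\dots$, with $s=(k-1)\mu$ and $\psi_t=t^k$, or with $\psi=1$ if $\xi$ is smooth. This proves the claims on $\{\tau=T\}$, and it remains to let $L\to\infty$.
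\end{proof}

\begin{remark}
For $\sH=1/2$ a lower bound on $\sigma$ is necessary in Theorem \ref{thm:wp}. In case (P), let $A(z)=(z^1+bz^2,bz^1+z^2)$ and $g=0$. For a fixed frequency $\zeta$, the vector $Y=\E\big(|\hat p^1|^2+|\hat p^2|^2,\,2\operatorname{Re}\hat p^1\overline{\hat p^2}\big)$ solves
\[
Y'=-|\zeta|^2\begin{pmatrix}2&2b\\2b&2+\sigma^2\end{pmatrix}Y .
\]
If $\sigma^2<2(b^2-1)$, the matrix has a negative eigenvalue, and second moments grow like $e^{c|\zeta|^2t}$.
\end{remark}

\subsection{The regularizing effect}
For monotone systems we can allow rough initial data and merely Lipschitz $A$, and the solution is unique without any regularity requirement.

\begin{theorem}\label{thm:smoothing}
Let Assumptions \ref{as:A}--\ref{as:noise} hold, and suppose that
\begin{equation}\label{eq:mono}
(A(z)-A(\tilde z))\cdot(z-\tilde z)\geq\lambda|z-\tilde z|^2\qquad\text{for all }z,\tilde z .
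\end{equation}
Then for every $\xi$ in the closure of $V^n$ in $H^{-1}$, equation \eqref{eq:main} has a unique solution $p$. It is almost surely locally H\"older continuous on $(0,T]\times\bT^d$, and for all $\rho\in(0,T/2]$
\begin{equation}\label{eq:smoothing}
\E\sup_{t\in[\rho,T]}\|p_t\|^q_{C^\alpha}\leq C\rho^{-q(d+3)/4}\big(\|\xi\|_{H^{-1}}+G\big)^q,
\end{equation}
where $C$ depends only on $d,n,\lambda,\Lambda,q,T$ and $r_0$. If $A$ and $g$ are smooth, then almost surely $p\in C((0,T];C^\infty)$.
\end{theorem}

\begin{proof}
Since $S_t$ is unitary, existence and uniqueness follow from \eqref{eq:mono} and \cite{KR}. By \eqref{eq:energy}, the map $\xi\mapsto v_t$ is pathwise non-expansive in $H^{-1}$, and $\cE(t)\leq\|\xi\|_{H^{-1}}+CG$.

Suppose first that $\xi$ is smooth. By \eqref{eq:energy}, \eqref{eq:mono} and \eqref{eq:error}, $v^\varepsilon\to v$ in $L_2(\Omega;C([0,T];H^{-1}))$. Hence $v$ inherits \eqref{eq:uniform}, and Lemma \ref{lem:key} applies to $v$ with $\varepsilon=0$. Let $\nu=(d+3)/4$ and
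\[
M^*=\sup_{t\in(0,T]}t^\nu M(t)<\infty .
\]
In \eqref{eq:key} we choose $R=r_0\wedge(\sqrt t/2)$, so that $t-2R^2\geq t/2$ and the term with $M(0)$ is absent. Multiplying by $t^\nu$, we find
\[
M^*\leq2^{\nu-d-2}M^*+C\big(\|\xi\|_{H^{-1}}+G\big).
\]
The first term can be absorbed, and \eqref{eq:embed} then bounds $\E\|v\|^q_{C^\alpha([\rho,T]\times\bT^d)}$ by the right-hand side of \eqref{eq:smoothing}. This bound extends to general $\xi$ by approximation in $H^{-1}$ and Fatou's lemma.

Finally, let $A$ and $g$ be smooth. By \eqref{eq:mono} and \eqref{eq:energy}, the estimate \eqref{eq:linear} for $a=DA(p)$ holds pathwise. So Step 2 of the previous proof can be carried out on $[\rho,T]$ for fixed $\omega$, with $\psi_t=(t-\rho)^k$.
\end{proof}

\begin{remark}\label{rem:SY}
The theorem fails for $\sigma=0$. For $d=5$ and $n=14$, the construction in \cite{SY} gives a smooth, uniformly convex $F$ with bounded Hessian, and a non-zero weak solution $U\in H^1_{\mathrm{loc}}$ of $\Div DF(\nabla U)=0$ that is smooth away from the origin and homogeneous of negative degree. Let $\bar u=\chi U$, where the cut-off $\chi$ equals one on a small ball $B_{2r}$. Then $f=\Div DF(\nabla\bar u)$ is smooth on $\bT^d$, has mean zero and vanishes on $B_{2r}$. For $A=DF$ and a smooth $g$ with $\Div g=-f$, the function $\bar u$ is an unbounded stationary solution of \eqref{eq:G}.

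The estimate \eqref{eq:smoothing} fails also for $g=0$. Let $u$ be the solution starting from $\bar u$. Testing the equation for $u-\bar u$ with $e^{2k(2r-|x|)_+}(u-\bar u)$ and optimizing over $k$ gives $\|u_t-U\|_{L_2(B_r)}\leq Ce^{-c/t}$. By the homogeneity of $U$, this forces $\|u_t\|_{L_\infty}\geq e^{c'/t}$ for small $t$. A Brownian motion common to all components only translates this solution.
\end{remark}

\begin{remark}
Because of Lemma \ref{lem:compact}, the constant $\sigma_0$ is not explicit. We do not know whether, under \eqref{eq:mono}, Brownian noise of small intensity suffices. The proofs use that the flux is a function of $p$ and $x$ alone, so they do not cover general systems with drift $\Div(a(x,u)\nabla u)$.
\end{remark}

\section{Cross-Diffusion Systems}
We turn to \eqref{eq:SKT} with $u_0=\xi$. Solutions are understood as in Definition \ref{def:sol}, without the normalization of the mean, and $v=S^{-1}u$. By Theorem \ref{thm:wp} and Remark \ref{rem:noise}, a solution remains smooth as long as it is bounded. So what is needed is a supremum estimate.

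\begin{assumption}\label{as:SKT}
There are constants $c,K>0$ such that for all $j,k$
\[
0<\theta_j\leq K,\qquad0\leq a_{jk}\leq K,\qquad\theta_j+a_{jj}\geq c .
\]
The functions $\xi^j$ are smooth and non-negative. Moreover, $\sigma>0$ and $\sH<1/(2\varkappa)$, where $\varkappa=2(d+2)^2+d+6$.
\end{assumption}

The last condition holds if $\sH\leq(2d+6)^{-2}$. We have not tried to optimize it. In this section, constants called $N$ depend only on $d,n,c,K$ and $T$. The first lemma is a form of the irregularity of fractional Brownian motion established in \cite{CG}.

\begin{lemma}\label{lem:W}
Under Assumption \ref{as:SKT}, the random variable
\[
\cW=1+\sum_{j\neq k}\ \sup_{\zeta\in\bZ^d}\ \sup_{t\leq T}|\zeta|^\varkappa\Big|\int_0^te^{\mathrm i\zeta\cdot(w^k_s-w^j_s)}\,ds\Big|
\]
has moments of all orders.
\end{lemma}

\begin{proof}
Let $\varkappa<\varkappa'<1/(2\sH)$, $\zeta\neq0$ and $\delta=|\zeta|^{-2\varkappa'}$. By \eqref{eq:cond}, for $s\geq\delta$ the conditional expectation of the integrand given $\cF_{s-\delta}$ has modulus $\exp(-\sigma^2|\zeta|^{2-4\varkappa'\sH})$. By Lemma \ref{lem:mart}, the supremum over $t$ of the integral therefore has $L_q(\Omega)$-norm $O(|\zeta|^{-\varkappa'})$. We multiply by $|\zeta|^\varkappa$ and sum the $q$-th powers over $\zeta$, for any $q>d/(\varkappa'-\varkappa)$.
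\end{proof}

\begin{lemma}\label{lem:moser}
Let Assumption \ref{as:SKT} hold. Fix $\omega$ and $\tau\leq T$, and let $u\in C([0,\tau];C^2)$ be a non-negative solution of \eqref{eq:SKT} on $[0,\tau]$. Then
\begin{equation}\label{eq:sup}
\|u\|_{L_\infty(\bT_\tau)}\leq N\cW^{1/2}\big(1+\|\xi\|_{L_\infty}\big)^{d+5}.
\end{equation}
\end{lemma}

\begin{proof}
Let $X=1+\|\xi\|_{L_\infty}$ and $M=1+\|u\|_{L_\infty(\bT_\tau)}$. Fix $j$. The function $y=v^j$ solves
\[
\D_ty=\Delta(\theta_jy+a_{jj}y^2+by),\qquad b_t(x)=\sum_{k\neq j}a_{jk}v^k_t(x+w^k_t-w^j_t)\geq0 .
\]

\emph{Step 1: The coefficient $b$.} Since mass is conserved, $|\hat v^k_t(\zeta)|\leq X$ and $|\D_t\hat v^k_t(\zeta)|\leq N|\zeta|^2XM$. Integration by parts in time gives, for $k\neq j$ and $\zeta\neq0$,
\[
\Big|\int_0^t\hat v^k_s(\zeta)e^{\mathrm i\zeta\cdot(w^k_s-w^j_s)}\,ds\Big|\leq N\cW XM|\zeta|^{2-\varkappa}.
\]
For $L\geq1$, split $b=b^<+b^>$ into the frequencies $|\zeta|\leq L$ and $|\zeta|>L$, and let $Y_t=\int_0^t\Delta b^>_s\,ds$. Summing over $\zeta$ and recalling that $d+6-\varkappa=-2(d+2)^2$, we get
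\[
|\Delta b^<|\leq NXL^{d+2},\qquad\|Y_t\|_{C^2}\leq N_1\cW XML^{-2(d+2)^2},
\]
with $N_1\geq1$. We define $L$ by $L^{2(d+2)^2}=N_1\cW XM^2$ and put $P=XL^{d+2}$. Then
\begin{equation}\label{eq:Y}
|\Delta b^<|\leq NP,\qquad\|Y_t\|_{C^2}\leq1/M\leq1 .
\end{equation}

\emph{Step 2: Moser's iteration.} We use the variant from \cite{Al}. For $r\geq2$,
\begin{multline*}
\D_ty^r=\Delta\Big(\Big(\theta_j+\frac{2r}{r+1}a_{jj}y+b\Big)y^r\Big)\\-r(r-1)(\theta_j+2a_{jj}y+b)y^{r-2}|\nabla y|^2+(r-1)y^r\Delta b .
\end{multline*}
Let $I_r=\int y^re^{-(r-1)Y}dx$. The time derivative of the weight cancels the term with $\Delta b^>$. In the first term on the right we move the Laplacian onto the weight, and use that by \eqref{eq:Y}
\[
|\Delta e^{-(r-1)Y}|\leq Nr^2M^{-1}e^{-(r-1)Y}.
\]
Since $\theta_j+2a_{jj}y\geq c$ on $\{y\geq1\}$, we obtain
\[
I_r'+2c\int\big|\nabla(y\vee1)^{r/2}\big|^2e^{-(r-1)Y}dx\leq Nr^2PI_r .
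\]
For $Z=((y\vee1)e^{-Y})^{r/2}$, this and \eqref{eq:Y} imply
\[
I_r'+\frac ce\|\nabla Z\|^2_{L_2}\leq Nr^2P\|Z\|^2_{L_2},\qquad\|Z\|_{L_1}\leq eI_{r/2}+e^{r/2}.
\]
Nash's inequality states that $\|Z\|^2_{L_2}\leq\eta\|\nabla Z\|^2_{L_2}+N\eta^{-d/2}\|Z\|^2_{L_1}$ for $\eta\in(0,1]$. It yields
\[
I_r'\leq N(r^2P)^{1+d/2}\big(I_{r/2}+e^{r/2}\big)^2 .
\]
Hence the numbers $J_r=(eX)^r\vee\sup_{t\leq\tau}I_r(t)$ satisfy $J_r\leq N(r^2P)^{1+d/2}J_{r/2}^2$, and $J_1=eX$ by conservation of mass. Iterating over $r=2^l$, we find
\[
\sup_{\bT_\tau}ye^{-Y}\leq eX\prod_{l\geq1}\big(N(4^lP)^{1+d/2}\big)^{2^{-l}}\leq NXP^{1+d/2}.
\]
This holds for every $j$. By the choice of $L$, therefore,
\[
M\leq NX^{2+d/2}(\cW XM^2)^{1/4}.
\]
Dividing by $M^{1/2}$ and squaring gives \eqref{eq:sup}.
\end{proof}

\begin{theorem}\label{thm:SKT}
Under Assumption \ref{as:SKT}, the system \eqref{eq:SKT} has a unique non-negative H\"older continuous solution on $[0,T]$. Its paths belong to $C([0,T];C^\infty)$, and for all $q\geq1$
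\[
\E\|u\|^q_{L_\infty(\bT_T)}\leq C\big(1+\|\xi\|_{L_\infty}\big)^{q(d+5)},
\]
where $C$ depends only on $d,n,c,K,T,q,\sigma$ and $\sH$.
\end{theorem}

\begin{proof}
Let $\eta=\min_j\theta_j/(2(n+1)K)$. For an integer $l>\|\xi\|_{L_\infty}$, choose a smooth $\chi:\bR\to[-\eta,l+1]$ with $0\leq\chi'\leq1$ and $\chi(s)=s$ on $[0,l]$, and define
\[
A^j_l(z)=\theta_jz^j+\chi(z^j)\sum_ka_{jk}\chi(z^k).
\]
This map is smooth and Lipschitz continuous, and $\D_{z^j}A^j_l\geq\theta_j/2$. By Theorem \ref{thm:wp} and Remark \ref{rem:noise}, the system \eqref{eq:P} with $A=A_l$ and $g=0$ has a solution $u^{(l)}$ with paths in $C([0,T];C^\infty)$. Moreover $A^j_l(z)=z^j\mu^j(z)$ with a smooth function $\mu^j\geq\theta_j/2$. The classical maximum principle, applied in the frame of the $j$-th component, shows that $u^{(l)}\geq0$.

Let $\tau_l$ be the minimum of $T$ and the first time at which a component of $u^{(l)}$ reaches $l$. On $[0,\tau_l]$, the process $u^{(l)}$ solves \eqref{eq:SKT}, as well as the truncated systems of all higher levels. By the uniqueness part of Theorem \ref{thm:wp}, the processes $u^{(l)}$ are thus consistent. By Lemma \ref{lem:moser}, $\tau_l=T$ as soon as $l$ exceeds the right-hand side of \eqref{eq:sup}. So they define a solution on $[0,T]$, and the moment bound follows from Lemma \ref{lem:W}.

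Any other non-negative H\"older continuous solution solves the truncated system until it reaches the level $l$. It therefore coincides with the one just constructed.
\end{proof}

\appendix
\section{}
Let $\Pi_l$, $l\geq0$, be smooth Littlewood--Paley multipliers whose symbols are supported in $\{2^{l-1}\leq|\zeta|\leq2^{l+1}\}$ and sum to one on $\bZ^d\setminus\{0\}$. The following is a version of Bony's paralinearization theorem. The proof follows Meyer \cite{Me}.

\begin{lemma}\label{lem:para}
Let $A$ be smooth with $A(0)=0$, let $\mu\in(0,1)$ and $s\geq0$. If $p$ has mean zero and $\|p\|_{C^\mu}\leq L$, then $R_l(p):=\Pi_lA(p)-DA(p)\Pi_lp$ satisfies
\[
\sum_l4^{l(s+\mu)}\|R_l(p)\|^2_{L_2}\leq C(A,L,d,\mu,s)\|p\|^2_{H^s}.
\]
\end{lemma}

\begin{proof}
Let $p_i=\Pi_ip$ and $m_i=\int_0^1DA(p_0+\dots+p_{i-1}+tp_i)\,dt$, so that $A(p)=\sum_im_ip_i$. Since $\|p_i\|_{L_\infty}\leq C2^{-\mu i}$, Bernstein's inequality and the chain rule give
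\[
\|m_i-DA(p)\|_{L_\infty}\leq C2^{-\mu i},\qquad\|\nabla^km_i\|_{L_\infty}\leq C_k2^{(k-\mu)i}\quad(k\geq1).
\]
We have $R_l(p)=\sum_i\big(\Pi_l(m_ip_i)-DA(p)\Pi_lp_i\big)$. If $|i-l|\leq2$, the summand equals $[\Pi_l,m_i]p_i+(m_i-DA(p))\Pi_lp_i$, and the commutator has norm at most $C2^{-l}\|\nabla m_i\|_{L_\infty}$ on $L_2$. If $|i-l|\geq3$, then $\Pi_lp_i=0$, and only frequencies of $m_i$ of size at least $2^{(i\vee l)-2}$ contribute. So $m_i$ may be replaced by a function bounded by $C_k2^{-k(i\vee l)}\|\nabla^km_i\|_{L_\infty}$. In total,
\[
\|R_l(p)\|_{L_2}\leq C_k\sum_i2^{-k(l-i)_+}2^{-\mu i}\|p_i\|_{L_2}.
\]
The claim follows from Young's convolution inequality, with $k>s+\mu$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ag} A. Agresti, Delayed blow-up and enhanced diffusion by transport noise for systems of reaction-diffusion equations, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 12 (2024).
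\bibitem{Ag2} A. Agresti, On the absence of blow-up in the 3D Navier--Stokes equations with transport noise, arXiv:2607.15140.
\bibitem{ASV} A. Agresti, M. Sauerbrey, M. Veraar, A stochastic flow approach to De Giorgi--Nash--Moser estimates for SPDEs with smooth transport noise, arXiv:2511.12692.
\bibitem{Al} N. D. Alikakos, $L^p$ bounds of solutions of reaction-diffusion equations, \emph{Comm. Partial Differential Equations} 4 (1979).
\bibitem{AL} M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem{BF} L. Beck, F. Flandoli, A regularity theorem for quasilinear parabolic systems under random perturbations, \emph{J. Evol. Equ.} 13 (2013).
\bibitem{CG} R. Catellier, M. Gubinelli, Averaging along irregular curves and regularisation of ODEs, \emph{Stochastic Process. Appl.} 126 (2016).
\bibitem{CDJ} X. Chen, E. S. Daus, A. J\"ungel, Global existence analysis of cross-diffusion population systems for multiple species, \emph{Arch. Ration. Mech. Anal.} 227 (2018).
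\bibitem{ChG} K. Chouk, M. Gubinelli, Nonlinear PDEs with modulated dispersion I: nonlinear Schr\"odinger equations, \emph{Comm. Partial Differential Equations} 40 (2015).
\bibitem{DGer} K. Dareiotis, M. Gerencs\'er, Local $L_\infty$-estimates, weak Harnack inequality, and stochastic continuity of solutions of SPDEs, arXiv:1503.04472.
\bibitem{DG} K. Dareiotis, B. Gess, Supremum estimates for degenerate, quasilinear stochastic partial differential equations, arXiv:1712.06655.
\bibitem{dRS} B. de Rijk, G. Schneider, Global existence and decay in nonlinearly coupled reaction-diffusion-advection equations with different velocities, \emph{J. Differential Equations} 268 (2020).
\bibitem{DGP} T. D. Drivas, L. Galeati, U. Pappalettera, Anomalous dissipation and regularization in isotropic Gaussian turbulence, arXiv:2509.10211.
\bibitem{FGL} F. Flandoli, L. Galeati, D. Luo, Delayed blow-up by transport noise, \emph{Comm. Partial Differential Equations} 46 (2021).
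\bibitem{FGP} F. Flandoli, M. Gubinelli, E. Priola, Well-posedness of the transport equation by stochastic perturbation, \emph{Invent. Math.} 180 (2010).
\bibitem{HNP} L. T. Hoang, T. V. Nguyen, T. V. Phan, Gradient estimates and global existence of smooth solutions to a cross-diffusion system, \emph{SIAM J. Math. Anal.} 47 (2015).
\bibitem{HWW} E. P. Hsu, Y. Wang, Z. Wang, Stochastic De Giorgi iteration and regularity of stochastic partial differential equations, \emph{Ann. Probab.} 45 (2017).
\bibitem{KR} N. V. Krylov, B. L. Rozovskii, Stochastic evolution equations, \emph{J. Soviet Math.} 16 (1981).
\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov, N. N. Ural'ceva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.
\bibitem{Le} K. L\^e, A stochastic sewing lemma and applications, \emph{Electron. J. Probab.} 25 (2020).
\bibitem{Me} Y. Meyer, Remarques sur un th\'eor\`eme de J.-M. Bony, \emph{Rend. Circ. Mat. Palermo} (2), suppl.\ 1 (1981).
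\bibitem{MS} C. Mooney, O. Savin, Some singular minimizers in low dimensions in the calculus of variations, \emph{Arch. Ration. Mech. Anal.} 221 (2016).
\bibitem{MRS} S. M\"uller, M. O. Rieger, V. \v Sver\'ak, Parabolic systems with nowhere smooth solutions, \emph{Arch. Ration. Mech. Anal.} 177 (2005).
\bibitem{Ne} J. Ne\v cas, Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity, in \emph{Theory of nonlinear operators}, Akademie-Verlag, Berlin, 1977.
\bibitem{SKT} N. Shigesada, K. Kawasaki, E. Teramoto, Spatial segregation of interacting species, \emph{J. Theoret. Biol.} 79 (1979).
\bibitem{Si} L. Simon, Schauder estimates by scaling, \emph{Calc. Var. Partial Differential Equations} 5 (1997).
\bibitem{SY} V. \v Sver\'ak, X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals, \emph{Proc. Natl. Acad. Sci. USA} 99 (2002).
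\end{thebibliography}

\end{document}
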